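\documentclass{article}
\usepackage{amsmath,amssymb}
\title{\textsf{Andrews-Curtis Graphs of Finite Groups\\ are Expanders, Already for Pairs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\maketitle

\begin{abstract}
Borovik, Lubotzky and Myasnikov proved that, in the Andrews-Curtis graph of a
finite group, the tuples lying over one component of the graph of the
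abelianisation form a connected set. We prove that they form an expander. The
main case is that of pairs, where the spectral gap is bounded below by an
absolute constant; for $k$-tuples it has exact order $1/k$. For relativised
graphs of pairs there is no absolute bound, and we find the optimal bound in
terms of the rank of the largest nilpotent quotient.
\end{abstract}

\section{Andrews-Curtis graphs and their spectra}

Fix a group $G$ and an integer $k\ge2$. An \emph{AC-move} changes one entry of a
tuple $(x_1,\dots,x_k)\in G^k$ in one of four ways:
\[
(1)\ x_i\to x_ix_j^{\pm1},\quad (2)\ x_i\to x_j^{\pm1}x_i,\quad
(3)\ x_i\to x_i^{-1},\quad (4)\ x_i\to x_i^w,
\]
where $j\ne i$ and $w\in G$. These moves are the edges of the
\emph{Andrews-Curtis graph} $\Delta_k(G)$, whose vertices are the tuples with
normal closure $G$. Write $d_G(G)$ for the least length of such a tuple. Andrews
and Curtis \cite{AC} conjectured that $\Delta_k(F_k)$ is connected for the free
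group $F_k$; the best known candidates for counterexamples \cite{AK} are pairs.
For finite groups the components are known.

\begin{fact}[Borovik, Lubotzky and Myasnikov \cite{BLM}]\label{f:blm}
If $G$ is finite and $k\ge\max\{d_G(G),2\}$, then each component of
$\Delta_k(G/G')$ has connected preimage in $\Delta_k(G)$.
\end{fact}

Myropolska \cite{Myr} and Guyot \cite{Guy} obtained the same conclusion for
certain infinite groups. We keep $G$ finite and strengthen the conclusion.

A \emph{random move} is obtained by choosing its type (1)--(4), the ordered pair
$i\ne j$, the sign and the element $w$ uniformly and independently. Let $T$ be
the Markov operator of the resulting symmetric random walk. The \emph{spectral
gap} of a union of components is $1-\lambda_2$, where
$1=\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues of $T$ on it.
Fact~\ref{f:blm} says that certain spectral gaps are non-zero. Our main theorem
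determines them up to an absolute factor.

\begin{theorem}\label{t:main}
There is an absolute constant $c>0$ with the following property. Let $G\ne1$ be a
finite group and $k\ge\max\{d_G(G),2\}$. Then the preimage in $\Delta_k(G)$ of any
component of $\Delta_k(G/G')$ has spectral gap between $c/k$ and $2/k$.
\end{theorem}

The substance of the theorem is the case $k=2$; longer tuples yield to a softer
argument, which is left to the last section. The usual explanation of expansion
in graphs of tuples, due to Lubotzky and Pak \cite{LP}, is property~(T) for
${\rm Aut}\,F_k$, now known for $k\ge4$ \cite{KNO,KKN,Nit}. It is not available
for pairs, because ${\rm Aut}\,F_2$ maps onto the virtually free group
${\rm GL}_2(\Z)$. Indeed, Asada's congruence subgroup theorem for
${\rm Aut}\,F_2$ \cite{As} implies that the graphs of generating pairs with moves
(1)--(3) alone have components with arbitrarily small gap. For $k=2$ and
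$G=(\Z/n\Z)^2$, Theorem~\ref{t:main} amounts to the following classical result,
which we shall use.

\begin{fact}[Selberg \cite{Sel}; see {\cite[\S4.4]{Lub}}]\label{f:sel}
There is an absolute constant $C$ such that, in any unitary representation of\/
${\rm SL}_2(\Z/n\Z)$, a vector moved by at most $\varepsilon$ by the elementary
matrices $e_{12}(1)$ and $e_{21}(1)$ lies within $C\varepsilon$ of an invariant
vector.
\end{fact}

Thus Theorem~\ref{t:main} extends Selberg's theorem from abelian groups to all
finite groups. It also produces graphs of bounded degree. Let $\Delta_k^S(G)$ be
the graph in which $w$ is restricted to a symmetric generating set $S$.

\begin{corollary}\label{c:S}
If the Cayley graph of $(G,S)$ has spectral gap at least $\lambda\in(0,1]$, then
the walk with $w$ uniform in $S$ has gap at least $c\lambda/k$ on every component
of $\Delta_k^S(G)$. In particular, if the Cayley graphs of $(G_n,S_n)$ are
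expanders of bounded degree, so are the components of $\Delta_2^{S_n}(G_n)$.
\end{corollary}

\section{Relativised graphs and random elements of normal subgroups}

Let $N\ne1$ be a normal subgroup of a finite group $G$. The \emph{relativised
graph} $\Delta_k^G(N)$ consists of the $k$-tuples whose normal closure in $G$ is
$N$, with the same moves and the same random walk. We assume that it is not
empty. A finite group $N$ with a group of operators $\Omega\le{\rm Aut}\,N$ is
covered by taking $G=N\rtimes\Omega$.

For pairs the behaviour of these graphs is governed by the largest nilpotent
quotient $N/\gamma_\infty(N)$. The \emph{rank} of a finite group is the least $r$
such that all its subgroups can be generated by $r$ elements.

\begin{theorem}\label{t:pairs}
There is an absolute constant $c>0$ such that the following hold, where $r$
denotes the rank of $N/\gamma_\infty(N)$.
\begin{itemize}
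\item[\rm(a)] An eigenfunction of $T$ on $\Delta_2^G(N)$ with eigenvalue greater
than $1-c$ depends only on the image of a pair in $N/\gamma_\infty(N)$.
\item[\rm(b)] Every component of $\Delta_2^G(N)$ has spectral gap at least
$c/(r+1)$.
\item[\rm(c)] For every $n\ge1$ there is an example with $N$ abelian and
$r=2^{n+1}$ in which every component has spectral gap at most $5/r$.
\end{itemize}
\end{theorem}

For perfect $N$, part (a) says that $\Delta_2^G(N)$ has gap at least $c$; its
connectivity is \cite[Theorem~2.1]{BLM}. The phenomenon in (c) is peculiar to
pairs:

\begin{theorem}\label{t:long}
For $k\ge3$, every component of $\Delta_k^G(N)$ has spectral gap at least $c/k$,
with $c>0$ absolute.
\end{theorem}

The components themselves are as predicted by the Relativised Finitary
AC-Conjecture of \cite{BLM}.

\begin{theorem}\label{t:rel}
For $k\ge2$, the components of $\Delta_k^G(N)$ are the preimages of the
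components of $\Delta_k^{G/N'}(N/N')$.
\end{theorem}

This last statement is a by-product of the proofs. Related qualitative results on
finite groups are attributed to unpublished work of Browning (see \cite{HM}), and
we make no claim of priority for it.

Borovik, Khukhro and Myasnikov \cite{BKM} proposed walks on $\Delta_k^G(N)$ as a
source of random elements of a normal subgroup of a black box group, and observed
rapid convergence in experiments, even with $k=2$. On a component with gap
$\gamma$, the lazy walk $(1+T)/2$ is within $|N|^{k/2}e^{-\gamma t/2}$ of the
uniform distribution, in total variation, after $t$ steps. This gives

\begin{corollary}
On every component of $\Delta_2^G(N)$ the lazy walk mixes in $O(\log^2|N|)$
steps. If $N=G$, or if $N$ is perfect, $O(\log|N|)$ steps suffice.
\end{corollary}

\section{Elementary properties of the walk}

From now on groups are finite, $\E$ denotes an average, and the constants in
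$\ll$ and $O(\cdot)$ are absolute. We write $[x,y]=x^{-1}x^y$. Let $V$ be the
vertex set of $\Delta_k^G(N)$. Functions on $V$ are extended by zero to $G^k$.
Norms are $\ell^2$-norms for the counting measure, and $\|f\|_W$ is the norm of
the restriction of $f$ to $W$. With $t$ a random move, put
\[
\En(f)=\langle(1-T)f,f\rangle=\tfrac12\,\E_t\|f\circ t-f\|^2 .
\]
Let $T_1,T_2$ be the averages of the moves of types (1) and (2), let $\iota_i$
invert $x_i$, and let $\Pi_i$ average over the conjugates of $x_i$. Then
\begin{equation}\label{e:T}
1-T=\frac{1-T_1}4+\frac{1-T_2}4+
\frac1{4k}\sum_i\bigl((1-\iota_i)+(1-\Pi_i)\bigr).
\end{equation}
Restricting $w$ to $S$ replaces $1-\Pi_i$ by an operator which is at least
$\lambda(1-\Pi_i)$, so Corollary~\ref{c:S} follows from Theorem~\ref{t:main}.

\begin{lemma}\label{l:easy}
{\rm(a)} Every component has spectral gap at most $2/k$.

{\rm(b)} If $k=2$, then $\|f\circ t-f\|^2\ll\En(f)$ for every move $t$, and hence
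for every product $t$ of boundedly many moves.

{\rm(c)} If a space of functions is preserved by all moves and fixed pointwise by
those of types {\rm(1)} and {\rm(2)}, then each eigenvalue of $T$ on it is $1$ or
at most $1-1/(4k)$.
\end{lemma}
\pf (a) The entry $x_1$ is not constant on a component. A function of $x_1$ with
mean zero has $\En(f)\le2\|f\|^2/k$, since only moves with $i=1$ affect it.
(b) Each move of types (1)--(3) has probability $\gg1$. For type (4) use
$\|f\circ t-f\|\le2\|f-\Pi_if\|$ and (\ref{e:T}).
(c) The operators $1-\iota_i$ and $1-\Pi_i$ all commute and have non-negative
integer eigenvalues. \eop

Throughout, $I$ is a non-empty proper subset of $\{1,\dots,k\}$ and $J$ is its
complement. For a tuple $x$, let $X_J$ be the normal closure in $G$ of
$\{x_j:j\in J\}$. Let $P_If(x)$ be the mean of $f$ over the tuples obtained by
multiplying the entries $x_i$, $i\in I$, by arbitrary elements of $X_J$. These
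\emph{block moves} (compare the M-transformations of \cite{BM}) do not leave the
component of $x$, and $P_I$ is an orthogonal projection. Put $P=\E_IP_I$.

For $M\trianglelefteq G$, let $Q_I=Q_I^M$ be the orthogonal projection which
averages each $x_i$, $i\in I$, over its coset of $M$, and put $Q^M=Q_IQ_J$. If
$M\le N$, let $\Hs_M$ be the space of functions on $V$ which depend only on the
image of a tuple modulo $M$. A function $f$ on $V$ is orthogonal to $\Hs_M$
exactly when $Q^Mf=0$.

\begin{lemma}\label{l:quot}
The map $\Delta_k^G(N)\to\Delta_k^{G/M}(N/M)$ is onto, with fibres of equal size.
Pulling functions back along it commutes with moves, with $T$ and with each
$P_I$.
\end{lemma}
\pf The second statement is clear. The first is Gasch\"utz's argument. The normal
closure $L$ of a lift of a vertex $\bar x$ satisfies $LM=N$. For each normal $L$
with $LM=N$, exactly $|L\cap M|^k$ lifts lie in $L^k$. By induction on $|L|$, the
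number of lifts with normal closure $L$ does not depend on $\bar x$. \eop

The next lemma lets us use induction without losing anything in the constants.

\begin{lemma}\label{l:min}
Let $\Phi$ be $T$ or $P$, and let $D$ be $N'$ or $\gamma_\infty(N)$. Consider the
assertion that all eigenfunctions of\/ $\Phi$ on $V$ with eigenvalue greater than
$1-c$ lie in $\Hs_D$. Suppose that it fails for $(G,N)$, but holds for
$(G/M,N/M)$ whenever $M\trianglelefteq G$ and $1\ne M\le D$. Then $D\ne1$, and
there is such an eigenfunction $f$ with $\|f\|=1$ and $Q^Mf=0$ for all these $M$.
\end{lemma}
\pf The self-adjoint operator $\Phi$ preserves each $\Hs_M$. So we can take
$f\perp\Hs_D$. Its projection to $\Hs_M$ satisfies the same eigenvalue equation,
hence lies in $\Hs_D$ by hypothesis, hence is zero. \eop

\begin{lemma}\label{l:two}
Suppose that $\|f\|=1$ and $Q^Mf=0$.

{\rm(a)} If $W$ is a union of cosets of $M^k$, then
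$\|f\|_W^2\le\|f-Q_If\|_W^2+\|f-Q_Jf\|_W^2$.

{\rm(b)} Let $B_I,B_J$ be the multiplications by the indicators of subsets of
$G^I$ and $G^J$. If the complement of the first subset has density at most
$\beta$ in every coset of $M^I$, then
\[
\|B_Jf\|\le\|B_J(1-Q_I)f\|+\|B_I(1-Q_J)f\|+\sqrt\beta .
\]
\end{lemma}
\pf (a) The projections $Q_I,Q_J$ act on functions on $W$ and commute, so
$1-Q_IQ_J\le(1-Q_I)+(1-Q_J)$. (b) We have
$\|B_Jf\|\le\|B_J(1-Q_I)f\|+\|Q_If\|$ and
\[
Q_If=Q_IB_I(1-Q_J)f+Q_I(1-B_I)(1-Q_J)f .
\]
By Cauchy--Schwarz, $\|Q_I(1-B_I)\|\le\sqrt\beta$. \eop

For a character $\chi$ put $\tilde\chi=\chi/\chi(1)$ and
$a_\chi=\frac12(1-{\rm Re}\,\tilde\chi)$. Write a function on $G$ as
$\phi=\sum\phi_\chi$, the sum of its isotypic components under right translation.
Averaging over a normal subgroup $M$ retains exactly the components with
$M\le\ker\chi$. By Schur's lemma, the average of the translations by the
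conjugates of $y$ multiplies $\phi_\chi$ by $\tilde\chi(y)$. Hence
\begin{equation}\label{e:F}
\E_{g\in G}\sum_x|\phi(xy^g)-\phi(x)|^2=4\sum_\chi a_\chi(y)\|\phi_\chi\|^2 .
\end{equation}

\section{Gauges}

We show that an almost invariant function cannot live on pairs of small elements.
For the circle group this is the idea behind the estimates of Burger \cite{Bur}
and Shalom \cite{Sha}.

\begin{definition}
A gauge on $G$ is a class function $a:G\to[0,1]$ such that $a(1)=0$,
$a(x^{-1})=a(x)$, $a(xy)\le2(a(x)+a(y))$ and
\begin{equation}\label{e:gauge}
\E_{g,\pm}\,a\bigl(x(y^{\pm1})^g\bigr)\ge a(x)+a(y)-2a(x)a(y).
\end{equation}
Its zero set is a normal subgroup, denoted by $\ker a$.
\end{definition}

We need two examples. If $\chi$ is afforded by an irreducible unitary
representation $\rho$, then $a_\chi(x)=\frac14\|\rho(x)-1\|^2$ in the normalised
Hilbert--Schmidt norm. So $\sqrt{a_\chi}$ is subadditive, and in particular
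$a_\chi([y,b])\le4a_\chi(y)$. The identity
$\E_g\tilde\chi(xy^g)=\tilde\chi(x)\tilde\chi(y)$ gives equality in
(\ref{e:gauge}). Thus $a_\chi$ is a gauge.

If $\Lambda$ is a transitive $G$-set, let $\ell_\Lambda(x)$ be the proportion of
points moved by $x$. This too is a gauge: it is subadditive, and (\ref{e:gauge})
holds because a point moved by exactly one of two permutations is moved by their
product.

\begin{lemma}\label{l:escape}
Let $a$ be a gauge and $h$ a function of norm $1$ on $G^2$ which vanishes on
$(\ker a)^2$. Then
\[
\sum_{x,y}|h(x,y)|^2\min\{a(x),a(y)\}\ge\tfrac1{12}-O\bigl(\En(h)^{1/2}\bigr).
\]
\end{lemma}
\pf Put $\varepsilon=\En(h)^{1/2}$, and let $\mu$ denote the mean with weights
$|h|^2$. On the invariant set $G^2\smallsetminus(\ker a)^2$ define
\[
q(x,y)=\frac{a(xy)}{a(x)+a(y)}\in[0,2].
\]
By Cauchy--Schwarz and Lemma~\ref{l:easy}(b),
$\mu(q\circ t)=\mu(q)+O(\varepsilon)$ for every product $t$ of boundedly many
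moves. Averaging over the maps $(x,y)\mapsto(x,(y^{\pm1})^g)$ and using
(\ref{e:gauge}), we get
\[
\mu(q)\ge1-2\mu(\min\{a(x),a(y)\})-O(\varepsilon).
\]
Now take the Nielsen transformation $\sigma(x,y)=(y,(xy)^{-1})$. If
$u\le v\le w$ are the numbers $a(x),a(y),a(xy)$, then
\[
q+q\circ\sigma+q\circ\sigma^2=\frac w{u+v}+\frac u{v+w}+\frac v{u+w}.
\]
The first term on the right is some $s\le2$, and the other two add up to at most
$\min\{1,1/s\}$. So the sum is at most $5/2$, and
$\mu(q)\le5/6+O(\varepsilon)$. Compare the two bounds. \eop

\section{Characters and permutation actions}\label{s:str}

By (\ref{e:F}), an almost invariant function of $(x,y)$ involves only characters
$\chi$ for which $a_\chi(y)$ is small. But $\chi$ varies with $y$, whereas
Lemma~\ref{l:escape} requires one fixed gauge. This section supplies it.

Write $\ell\preceq a$ if, for every $\alpha>0$, the pointwise inequality
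$\ell\le\alpha+C(\alpha)a$ holds with $C(\alpha)$ depending on $\alpha$ alone, and
not on the group or any other data. This relation is preserved by averaging.

\begin{proposition}\label{p:str}
A non-nilpotent group $H$ has a normal subgroup $K$, with
$1\ne K\le\gamma_\infty(H)$, and a transitive $H$-set $\Lambda$, with
$|\Lambda|>1$, such that
\begin{itemize}
\item[\rm(a)] $\ell_\Lambda\preceq a_\chi$ for every irreducible character $\chi$
of $H$ with $K\not\le\ker\chi$;
\item[\rm(b)] either $K$ is nilpotent and the Fitting subgroup $F(H)$ acts
trivially on $\Lambda$, or all orbits of $K$ on $\Lambda$ have at least $60$
points.
\end{itemize}
\end{proposition}

The proof uses the classification of finite simple groups and the following
results.

\begin{fact}\label{f:simple}
{\rm(a) (Gluck \cite{Gl})} There is an absolute $\kappa<1$ such that
$|\tilde\theta(t)|\le\kappa$ for every non-trivial irreducible character $\theta$
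and non-central element $t$ of a quasisimple group of Lie type.

{\rm(b) (Liebeck and Shalev \cite{LS})} There is an absolute $C$ such that, if
$\mathcal C\ne\{1\}$ is a conjugacy class of a non-abelian simple group $S$, then
$\mathcal C^m=S$ for all $m\ge C\log|S|/\log|\mathcal C|$.
\end{fact}

For a non-abelian simple group $S$, let $\lambda(t)$ be the proportion of points
moved by $t\in S$ in the natural action if $S={\rm Alt}_d$ with $d\ge60$, and in
the regular action otherwise.

\begin{lemma}\label{l:qs}
If $L$ is quasisimple, $S=L/Z(L)$, and $\theta$ is a non-trivial irreducible
character of $L$, then $\lambda\preceq1-|\tilde\theta|$ as functions on $S$.
\end{lemma}
\pf Fix $\alpha>0$ and let $\lambda(t)>\alpha$. We must bound
$1-|\tilde\theta(t)|$ below in terms of $\alpha$. It is positive, so finitely many
groups may be ignored. By Fact~\ref{f:simple}(a) we may assume that
$S={\rm Alt}_d$ with $d$ large. There are $s\ge\alpha d/3$ disjoint pairs of points
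$(p,p^t)$, and conjugating by even permutations of their second members gives
$s!/2$ distinct conjugates of $t$. By Fact~\ref{f:simple}(b), every element of $S$
is a product of $m=m(\alpha)$ conjugates of $t$.

The function $(2-2|\tilde\theta|)^{1/2}$ is the distance of the representing
matrix from the unitary scalars, so it is subadditive. It is at least $1$
somewhere, since $\E|\tilde\theta|^2=\theta(1)^{-2}\le1/4$. So it is at least
$1/m$ at $t$. \eop

\begin{lemma}\label{l:ss}
Let $K$ be a perfect normal subgroup of $H$ such that $K/Z(K)$ is a non-abelian
chief factor of $H$. Then there is a transitive $H$-set $\Lambda$, with all
$K$-orbits of size at least $60$, which satisfies
Proposition~{\rm\ref{p:str}(a)}.
\end{lemma}
\pf Write $K/Z(K)=S_1\times\dots\times S_n$ with $S_i$ simple, and let $b_i$ be the
image of $b\in K$ in $S_i$. If $S_1={\rm Alt}_d$ with $d\ge60$, then
${\rm Aut}\,S_1={\rm Sym}_d$, so $H$ acts on the disjoint union of the natural sets
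of the $S_i$; call this union $\Lambda$. Otherwise let $\Lambda$ be the set of
cosets of $C_H(S_1)$. The $K$-orbits have size $d$ or $|S_1|$, and
\[
\ell_\Lambda(b)=\E_{g\in H}\,\lambda((b^g)_1)\qquad(b\in K).
\]

\noindent\textsc{Claim 1.} \emph{$\ell_\Lambda\preceq a_\chi$ on $K$.}

The restriction $\chi|_K$ is a multiple of the sum of the conjugates of an
irreducible $\theta\ne1$. As $K$ is a central product of quasisimple groups
covering the $S_i$, the character $\theta$ is a product of irreducible characters
$\theta_i$ of these groups. Replacing $\theta$ by a conjugate, assume
$\theta_1\ne1$. Then $|\tilde\chi(b)|\le\E_g|\tilde\theta_1((b^g)_1)|$, and the
claim follows by averaging Lemma~\ref{l:qs}.

\medskip\noindent\textsc{Claim 2.}
\emph{$\ell_\Lambda(y)\le2\,\E_{b\in K}\ell_\Lambda([y,b])$ for all $y\in H$.}

In the alternating case, $\ell_\Lambda([y,b])$ is the proportion of points $p$
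with $p^{yb}\ne p^{by}$. Suppose $p^y\ne p$; then the stabiliser $K_p$ does not
fix $p^y$. As $b$ runs over a coset $K_pb_0$, the point $p^{by}$ is constant,
while $p^{yb}$ is uniformly distributed on at least two points. So they differ
with probability at least $1/2$. In the other case, $\ell_\Lambda(y)$ is the
proportion of the $S_i$ not centralised by $y$. For such $i$, the equation
$(b^y)_i=b_i$ defines a proper subgroup of $K$, so $[y,b]_i\ne1$ with probability
at least $1/2$.

\medskip
Since $a_\chi([y,b])\le4a_\chi(y)$, the two claims prove the lemma. \eop

For an element $u$ of an $H$-set, write $\ell_u$ for the gauge of its orbit.

\begin{lemma}\label{l:mod}
Let $U$ be a faithful irreducible $\F_pH$-module, $H\ne1$. There is a transitive
$H$-set $\Lambda$, $|\Lambda|>1$, such that $\ell_\Lambda\preceq\ell_u$ for all
non-zero $u\in U$.
\end{lemma}
\pf Suppose first that $U$ is not homogeneous for some abelian normal subgroup.
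Let $\Lambda$ be the set of homogeneous components. Counting the cycles of $y$ on
$\Lambda$ gives $\dim C_U(y)\le(1-\ell_\Lambda(y)/2)\dim U$. The orbit of $u$
contains a basis, and on average $y$ fixes $(1-\ell_u(y))\dim U$ vectors of a
random translate of this basis. Hence $\ell_\Lambda\le2\ell_u$.

We may now assume that all abelian normal subgroups act homogeneously. Their
non-trivial elements $z$ then fix no non-zero vector, so $\ell_u(z)=1$. If $H$ is
abelian, take $\Lambda=H$. Otherwise let $K$ be minimal among the non-central
normal subgroups, and put $K_0=K\cap Z(H)$. Every normal subgroup of $H$ properly
contained in $K$ lies in $K_0$, so $K/K_0$ is a chief factor. There are three
cases.

If $K$ is abelian, take $\Lambda=H/C_H(K)$. For $y\notin C_H(K)$ some $[y,b]$,
$b\in K$, is non-trivial, so $\ell_u(y)\ge1/2$.

If $K$ is non-abelian and $K/K_0$ is abelian, then $K_0=Z(K)$. The chief factor
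$K/K_0$ is not cyclic, so $C=C_H(K/K_0)\ne H$. Take $\Lambda=H/C$. For $y\notin C$
some $[[y,b],b']$, with $b,b'\in K$, is a non-trivial element of $K_0$, so
$\ell_u(y)\ge1/4$.

If $K/K_0$ is non-abelian, then $K=K'$ and $K_0=Z(K)$; take $\Lambda$ from
Lemma~\ref{l:ss}. The action on the orbit of $u$ is faithful, so the $K$-orbits in
it have a common size of at least $2$. Therefore constituents $\chi$ with
$K\not\le\ker\chi$ make up at least half of the degree of its permutation
character $\pi$. So $\ell_u=2a_\pi$ is at least a convex combination of these
$a_\chi$, and $\ell_\Lambda\preceq\ell_u$. \eop

\paragraph{Proof of Proposition~\ref{p:str}.}
Choose $K$ minimal among the non-trivial normal subgroups with $[K,H]=K$; one such
subgroup is $\gamma_\infty(H)$, and it contains the others. Let $K_0$ be the
intersection of $K$ with the hypercentre of $H$. Then $K_0\ne K$, and by
minimality $K_0$ contains every normal subgroup of $H$ properly contained in $K$.
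So $K/K_0$ is a non-central chief factor. Also $K_0\le Z(K)$, since
$\gamma_\infty(H)$ centralises the hypercentre. If $K/K_0$ is non-abelian, then
$K=K'$ and Lemma~\ref{l:ss} applies.

Let $K/K_0$ be an elementary abelian $p$-group. Then $K$ is nilpotent of class at
most $2$. Its Sylow $p$-subgroup is not in $K_0$, so $K$ is a $p$-group. The group
$U$ of linear characters of $K/K_0$ is a non-trivial irreducible $\F_pH$-module,
centralised by $F(H)$. Take $\Lambda$ from Lemma~\ref{l:mod} applied to
$H/C_H(U)$. Then (b) holds. For (a) it suffices to find, for each $\chi$, a
non-trivial $u\in U$ with $\ell_u\le16a_\chi$. Let $\theta\ne1$ be an irreducible
constituent of $\chi|_K$.

Suppose $\theta$ is linear. An element $y$ permutes the weight spaces of $K$, so
$|\tilde\chi(y)|\le1-\ell_\theta(y)$, whence $\ell_\theta\le2a_\chi$. The subgroup
$O^p(H)$ generated by the $p'$-elements centralises the hypercentral $p$-group
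$K_0$. It does not centralise $K/K_0$, as a $p$-group has no non-trivial
irreducible $\F_p$-module. Thus $[K,O^p(H)]=K$, and $\theta^g\ne\theta$ for some
$g\in O^p(H)$. Now $u=\theta^g\theta^{-1}$ lies in $U$, and
$\ell_u\le2\ell_\theta\le4a_\chi$.

Suppose $\theta$ is not linear. As $K$ has class $2$, $\theta$ vanishes outside
$Z(\theta)=\{b:|\tilde\theta(b)|=1\}$, a proper subgroup containing $K_0$. Take a
non-trivial $u\in U$ which is trivial on $Z(\theta)$. If $y$ moves $u^g$, then
$b\mapsto u^g([y,b])$ is a non-trivial linear character of $K$, so
$\theta^g([y,b])=0$ for at least half of the $b\in K$. Hence
$\E_b|\tilde\chi([y,b])|\le1-\ell_u(y)/2$, and
$\ell_u(y)\le4\,\E_ba_\chi([y,b])\le16a_\chi(y)$. \eop

\section{Proof of Theorem~\ref{t:main} for pairs}\label{s:pairs}

In this section $k=2$, and $Q_1,Q_2$ stand for $Q_{\{1\}},Q_{\{2\}}$.

\paragraph{Proof of Theorem~\ref{t:pairs}(a).}
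Take a counterexample with $|N|$ minimal, for a constant $c$ to be chosen. By
Lemma~\ref{l:min}, $N$ is not nilpotent, and there is a function $f$ on $V$ with
$\|f\|=1$ and $\En(f)=\varepsilon^2<c$ such that $Q^Mf=0$ for all non-trivial
$M\trianglelefteq G$ inside $\gamma_\infty(N)$. We show that $\varepsilon\gg1$,
which is a contradiction for small $c$.

Apply Proposition~\ref{p:str} to $N$. This gives a subgroup $K$ and an $N$-set
$\Lambda_0$, with point stabiliser $N_0$, say. Let $M\le\gamma_\infty(N)$ be the
normal closure of $K$ in $G$, let $\Lambda$ be the set of cosets of $N_0$ in $G$,
and put $\ell=\ell_\Lambda$. If $\chi$ is an irreducible character of $G$ with
$M\not\le\ker\chi$, then $\chi|_N$ has an irreducible constituent $\theta$ with
$K\not\le\ker\theta$. For $y\in N$,
\[
\ell(y)=\E_{g\in G}\,\ell_{\Lambda_0}(y^g),\qquad
a_\chi(y)=\E_{g\in G}\,a_\theta(y^g).
\]
So $\ell\preceq a_\chi$ on $N$. In particular $a_\chi\gg1$ on $N\cap Y$, where
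$Y=\{y\in G:\ell(y)\ge1/24\}$.

Let $B_1,B_2$ be the multiplications by the indicators of $x\in Y$ and of
$y\in Y$. Apply (\ref{e:F}) to $f(\cdot,y)$ and sum over $y$. The left side is
$O(\varepsilon^2)$ by Lemma~\ref{l:easy}(b). Together with the symmetric argument,
this gives
\begin{equation}\label{e:small}
\|B_2(1-Q_1)f\|\ll\varepsilon,\qquad\|B_1(1-Q_2)f\|\ll\varepsilon .
\end{equation}
On the other hand, $N$ acts non-trivially on $\Lambda$, so $f$ vanishes on
$(\ker\ell)^2$. Lemma~\ref{l:escape} yields
\begin{equation}\label{e:big}
\|B_1B_2f\|^2\ge\tfrac1{12}-\tfrac1{24}-O(\varepsilon)
=\tfrac1{24}-O(\varepsilon).
\end{equation}

In the first alternative of Proposition~\ref{p:str}(b), $M\le F(N)\le N_0$. Then
$M$ acts trivially on $\Lambda$, and $Y$ is a union of cosets of $M$. By
Lemma~\ref{l:two}(a) and (\ref{e:small}), $\|B_1B_2f\|\ll\varepsilon$.

In the second alternative, all $M$-orbits on $\Lambda$ have at least $60$ points.
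So $\E_{m\in M}(1-\ell(xm))\le1/60$ for every $x\in G$, and the complement of $Y$
has density at most $\frac{24}{23}\cdot\frac1{60}<\frac1{50}$ in every coset of
$M$. By Lemma~\ref{l:two}(b) and (\ref{e:small}),
$\|B_2f\|\le50^{-1/2}+O(\varepsilon)$.

In both cases (\ref{e:big}) forces $\varepsilon\gg1$. \eop

\paragraph{Proof of Theorem~\ref{t:main} for $k=2$.}
We show that, for a small absolute $c$, an eigenfunction on $\Delta_2(G)$ with
eigenvalue greater than $1-c$ is constant on the preimage of each component of
$\Delta_2(G/G')$. With Lemma~\ref{l:easy}(a), this proves the theorem. By what has
just been proved, we may assume that $G$ is nilpotent.

First, such an eigenfunction lies in $\Hs_{G'}$. In a minimal nilpotent
counterexample, $G$ is non-abelian, so $M=[G,Z_2(G)]$ is a non-trivial central
subgroup of $G$ contained in $G'$. Take $f$ from Lemma~\ref{l:min}. Commutation
$G\times Z_2(G)\to M$ is bimultiplicative, and any $(x,y)\in V$ generates $G$
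modulo $G'$. So $(b,b')\mapsto[x,b][y,b']$ is a homomorphism of $Z_2(G)^2$ onto
$M$. The map
\[
(x,y)\mapsto(x^by^{-1}y^{b'},\,y)=(x[x,b][y,b'],\,y)
\]
is a product of five moves. Averaging over $b,b'$ gives
$\|f-Q_1f\|^2\ll\En(f)$, and likewise for $Q_2$. By Lemma~\ref{l:two}(a),
$1\ll\En(f)<c$, a contradiction for small $c$.

So we may assume that $G$ is abelian. The moves (1), (2) then generate an action
of ${\rm SL}_2(\Z/|G|\Z)$. Its invariant functions form a subspace preserved by
all moves. On the orthogonal complement $\En(f)\gg\|f\|^2$ by Fact~\ref{f:sel},
and on the subspace itself Lemma~\ref{l:easy}(c) applies. So an eigenvalue greater
than $1-c$ equals $1$, and the eigenfunction is constant on components. \eop

\section{Block moves}

Here $k\ge2$ and $N\trianglelefteq G$ are arbitrary. Put
$\D(f)=\langle(1-P)f,f\rangle=\E_I\|f-P_If\|^2$.

\begin{proposition}\label{p:block}
If a function $f$ on $V$ is orthogonal to $\Hs_{N'}$, then $\|f\|^2\le40\,\D(f)$.
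\end{proposition}
\pf By Lemma~\ref{l:min} and induction, we may assume that $N'\ne1$, $\|f\|=1$,
and $Q^Mf=0$ for all $M$ in the set $\mathcal M$ of minimal normal subgroups of
$G$ contained in $N'$. Put $e_I=\|f-P_If\|$ and $X_j=X_{\{j\}}$. Note that if
$M\in\mathcal M$ and $x_j\notin C_G(M)$, then $M\le X_j$.

Suppose that some $M\in\mathcal M$ is non-abelian. Let $B_J$ be the multiplication
by the indicator of the event that $x_j\notin C_G(M)$ for some $j\in J$, and
define $B_I$ likewise. Then $B_J(1-Q_I)P_I=0$, so $\|B_J(1-Q_I)f\|\le e_I$. A coset
of $M$ meets $C_G(M)$ at most once, and $|M|\ge60$. By Lemma~\ref{l:two}(b), both
$\|B_If\|$ and $\|B_Jf\|$ are at most $e_I+e_J+60^{-1/2}$. Every tuple in $V$ has
an entry outside $C_G(M)$, so $\|B_If\|^2+\|B_Jf\|^2\ge1$. Hence $e_I+e_J\ge1/2$
for all $I$, and $\D(f)\ge1/16$.

Now let all members of $\mathcal M$ be abelian. We define when two indices
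$i\ne j$ are \emph{linked} in a tuple $x\in N^k$, distinguishing two cases.
\begin{itemize}
\item[(i)] Some $M\in\mathcal M$ is not central in $N$. Fix it, and call $i,j$
linked if $x_i,x_j\notin C_G(M)$.
\item[(ii)] All members of $\mathcal M$ are central in $N$. Call $i,j$ linked if
$[X_i,X_j]\ne1$.
\end{itemize}
Let $V_0$ be the set of tuples in $V$ with no linked indices.

\medskip\noindent\textsc{Claim 1.} $\|f\|^2_{V\smallsetminus V_0}\le4\D(f)$.

Let $W_I\subseteq N^k$ consist of the tuples in which an index in $I$ is linked to
an index in $J$. It is a disjoint union of cosets $xM^k$, with $M\in\mathcal M$,
throughout each of which $M\le X_I\cap X_J$. In case (i) use the fixed $M$. In
case (ii) choose $M\le[X_I,X_J]$ depending only on the subgroup $[X_I,X_J]$; this
subgroup does not change when entries are multiplied by elements of $Z(N)$. On
such a coset $P_If$ is $Q_I$-invariant and $P_Jf$ is $Q_J$-invariant. So
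Lemma~\ref{l:two}(a) gives $\|f\|^2_{W_I}\le e_I^2+e_J^2$. A random $I$ separates
two given indices with probability at least $1/2$, and the claim follows by
averaging.

\medskip\noindent\textsc{Claim 2.}
\emph{$\D(h)\ge\frac14\|h\|^2$ for every $h$ supported on $V_0$.}

Let $x\in V_0$. There is an index $j$ with $x_j\notin C_G(M)$ in case (i), or with
$X_j$ non-abelian in case (ii). Put $C=C_G(M)$ or $C=C_G(X_j)$ accordingly. Then
$X_j\not\le C$, and $i$ is linked to $j$ whenever $x_i\notin C$. So, if $j\in J$, a
random block move on $I$ takes $x$ out of $V_0$ with probability at least $1/2$.
As $j\in J$ with probability $1/2$, the symmetric non-negative matrix of $P$,
restricted to $V_0$, has row sums at most $3/4$. This proves the claim.

\medskip
Let $h$ be the restriction of $f$ to $V_0$. The seminorm $\sqrt\D$ is at most the
norm, so $\frac12\|h\|\le\sqrt{\D(f)}+\|f-h\|\le3\sqrt{\D(f)}$. Hence
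$1\le36\,\D(f)+4\,\D(f)$. \eop

\paragraph{Proof of Theorem~\ref{t:rel}.}
The indicator of a component is fixed by $P$, so it lies in $\Hs_{N'}$ by
Proposition~\ref{p:block}. Thus tuples with the same image modulo $N'$ lie in the
same component. Paths in the quotient graph lift, and the theorem follows. \eop

It remains to consider block moves on the abelianisation. For a ring $R$, let
$E_k(R)\le{\rm GL}_k(R)$ be generated by the elementary matrices. Let $U_I$ be the
group of matrices which add to each coordinate in $I$ an $R$-linear combination of
the coordinates in $J$.

\begin{lemma}\label{l:ring}
Let $R$ be a finite ring and $f$ a vector in a finite-dimensional unitary
representation of\/ ${\rm GL}_k(R)$. If every element of every $U_I$ moves $f$ by
at most $\varepsilon$, then $f$ is within $O(\varepsilon)$ of an
$E_k(R)$-invariant vector.
\end{lemma}
\pf For $k\ge3$, split the indices into three non-empty blocks. By a theorem of
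Ershov and Jaikin-Zapirain \cite[Theorem~5.5]{EJ}, the union of the six resulting
groups of block elementary matrices has Kazhdan constant at least $1/8$ in
$E_k(R)$. Each of these groups lies in some $U_I$.

For $k=2$ we argue in the manner of Dennis and Vaserstein \cite{DV}. A finite ring
has stable rank one, so three elementary operations make an invertible matrix
diagonal. By Whitehead's identity, ${\rm diag}(u,u^{-1})$ is a product of six
elementary matrices. Diagonal matrices normalise $U_{\{1\}}$ and $U_{\{2\}}$. So
any $g,h\in{\rm GL}_2(R)$ can be written as $g={\rm diag}(u,1)e$ and
$h={\rm diag}(1,v)e'$, with $e,e'$ products of at most nine elementary matrices.
The two diagonal factors commute, so $[g,h]$ is a product of at most $36$
elementary matrices.

The average of all commutators acts as the scalar $d^{-2}$ in an irreducible
representation of degree $d$. Hence $f$ is within $O(\varepsilon)$ of its
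projection $f'$ to the sum of the one-dimensional subrepresentations. There the
projections onto the fixed vectors of $U_{\{1\}}$ and $U_{\{2\}}$ commute. Their
product takes $f'$ to an $E_2(R)$-invariant vector within $2\varepsilon$ of it.
\eop

\begin{corollary}\label{c:block}
If $f$ has sum zero on every component of $\Delta_k^G(N)$, then
\[
\|f\|^2\ll\max_I\|f-P_If\|^2+k\,\En(f).
\]
\end{corollary}
\pf The group $N/N'$ is a module over $R=(\Z/|N|\Z)G$. By Lemma~\ref{l:quot},
${\rm GL}_k(R)$ acts unitarily on $\Hs_{N'}$, and there $P_I$ is the average over
$U_I$. Let $\Hs^\circ\subseteq\Hs_{N'}$ be the space of $E_k(R)$-invariant
functions. Both spaces are preserved by all moves and all $P_I$, and both contain
the indicators of the components. So it suffices to treat separately the parts of
$f$ in $\Hs_{N'}^\perp$, in $\Hs_{N'}\ominus\Hs^\circ$ and in $\Hs^\circ$. Apply,
respectively, Proposition~\ref{p:block}, Lemma~\ref{l:ring} and
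Lemma~\ref{l:easy}(c). \eop

\section{Relativised graphs of pairs}

\paragraph{Proof of Theorem~\ref{t:pairs}(b).}
By part (a) we may assume that $N$ is nilpotent, of rank $r\ge1$. By
Corollary~\ref{c:block} and symmetry, it suffices to prove that
\begin{equation}\label{e:r}
\|f-P_{\{1\}}f\|^2\ll r\,\En(f)
\end{equation}
for every function $f$ on $V$.

Partition $V$ according to the subgroup $H=\langle x,y\rangle$. Since $H$ is
nilpotent, its generating pairs are precisely the vertices of $\Delta_2(H)$. Let
$\En_H(f)$ be the value of the form $\En$ of that graph on the restriction of $f$.
The function $\Pi_if$ is invariant under conjugation of the $i$th entry by $H$, so
(\ref{e:T}) gives $\sum_H\En_H(f)\le\En(f)$. Apply Theorem~\ref{t:main}, proved for
pairs in Section~\ref{s:pairs}, to every $H$. It shows that $f$ is within
$O(\En(f)^{1/2})$ of a function invariant under the moves (1)--(3). With
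Lemma~\ref{l:easy}(b), it follows that $(x,y)\mapsto(x(y^n)^g,y)$ moves $f$ by
$O(\En(f)^{1/2})$, uniformly in $n\in\Z$ and $g\in G$. By (\ref{e:F}),
\begin{equation}\label{e:pow}
\sum_{\chi,y}\E_n\,a_\chi(y^n)\,\|f(\cdot,y)_\chi\|^2\ll\En(f),
\end{equation}
where $n$ is uniform modulo $|G|$.

The number $2\chi(1)\E_na_\chi(y^n)$ is the codimension of the fixed space of $y$
in the representation affording $\chi$. Let $y\in N\smallsetminus\ker\chi$. Some
power $z$ of $y$, of order a power of a prime $p$, lies outside $\ker\chi$. The
normal closure of $z$ in $G$ has no non-zero fixed vector. It is a $p$-subgroup of
$N$, so by Burnside's basis theorem it is generated by at most $r$ conjugates of
$z$. The fixed space of $z$, and therefore that of $y$, has codimension at least
$\chi(1)/r$. Thus $\E_na_\chi(y^n)\ge1/(2r)$. Since
$\|f-P_{\{1\}}f\|^2$ is the sum of $\|f(\cdot,y)_\chi\|^2$ over the $(\chi,y)$ with
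$y\notin\ker\chi$, inequality (\ref{e:pow}) gives (\ref{e:r}). \eop

\paragraph{Proof of Theorem~\ref{t:pairs}(c).}
Let $\Omega$ be elementary abelian of order $2^n$. Put $R=\F_3\Omega$, $N=R^2$ and
$G=N\rtimes\Omega$, so that $r=2^{n+1}$. The vertices are the bases of the
$R$-module $N$; identify them with ${\rm GL}_2(R)$. The moves are the right
multiplications by the $e_{ij}(\pm1)$ and by diagonal matrices with one entry $1$
and the other in $\{-1\}\cup\Omega$.

The epimorphism ${\rm GL}_2(\F_3)\to{\rm PGL}_2(\F_3)\cong{\rm Sym}_4\to{\rm Sym}_3$
gives an action on three points. Elementary matrices act as $3$-cycles, and
${\rm diag}(-1,1)$ and ${\rm diag}(1,-1)$ act as the same transposition. Label the
points by $\F_3$ so that this transposition is $z\mapsto-z$. Now $R$ is a direct
product of copies of $\F_3$. Using this action in every factor, we obtain a right
action of ${\rm GL}_2(R)$ on the set $R$ in which $e_{ij}(1)$ adds $1$ or $-1$, and
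${\rm diag}(u,v)$ multiplies by $uv$.

The group generated by the moves includes the translations by elements of
$\Omega$, so it is transitive on $R$. Hence the equivariant map
$g\mapsto0\cdot g$ carries the uniform distribution on any component to the
uniform distribution on $R$. Let $f(z)$ be the number of non-zero coefficients of
$z\in R$ in the basis $\Omega$. Its variance is $\frac29\cdot2^n=r/9$, and no move
changes it by more than $1$. So the gap is at most $\frac12\cdot\frac9r<5/r$. \eop

\section{Longer tuples}

We first extend Lemma~\ref{l:escape} to any number of entries.

\begin{lemma}\label{l:hardy}
Let $a$ be a gauge, $m\ge2$, and $h\ge0$ a function on $G^m$ which vanishes on
$(\ker a)^m$. Then
\[
\|h\|^2\ll m\,\En(h)+\frac1m\sum_j\sum_y a(y_j)h(y)^2 .
\]
\end{lemma}
\pf Denote the last term by $A$, and let $s=s(y)$ be the number of entries of $y$
outside $\ker a$. The case $m=2$ follows from Lemma~\ref{l:escape}. Apply it to
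two of the entries, with the others frozen and with $h$ restricted to the
invariant set on which these two are not both in $\ker a$. Summing over the frozen
entries and averaging over the two positions, we get
\begin{equation}\label{e:dense}
\sum_y\frac{s(y)}m\,h(y)^2\ll\En(h)+A .
\end{equation}
A random move of type (1) raises $s$ by one with probability
$\frac{s(m-s)}{m(m-1)}$, and lowers it by one with probability at most
$\frac{s(s-1)}{m(m-1)}$. So the function $\phi=1/s$ on the invariant set
$\{s\ge1\}$ satisfies
\[
1-\frac{T_1\phi}\phi\ge\frac1{m(m-1)}\Bigl(\frac{s(m-s)}{s+1}-s\Bigr)
\ge\frac{1-3s/m}{2(m-1)} .
\]
The inequality
$2h(y)h(z)\le h(y)^2\phi(z)/\phi(y)+h(z)^2\phi(y)/\phi(z)$ and the symmetry of
$T_1$ give $\langle T_1h,h\rangle\le\sum h^2\,T_1\phi/\phi$. Hence
\[
\sum_y\Bigl(1-\frac{3s(y)}m\Bigr)h(y)^2\le2(m-1)\langle(1-T_1)h,h\rangle
\le8m\,\En(h).
\]
Add three times (\ref{e:dense}). \eop

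\paragraph{Proof of Theorem~\ref{t:long}.}
By Corollary~\ref{c:block}, it suffices to show that
\begin{equation}\label{e:k}
\|f-P_If\|^2\ll k\,\En(f)
\end{equation}
for all $I$ and $f$. (Whole blocks are used for a similar purpose in Kassabov's
work on ${\rm SL}_k(\Z)$ \cite{Kas}.)

Assume first that $m=|J|\ge k/2$; then $m\ge2$. Decompose $f=\sum f_\psi$ into
isotypic components in the variables indexed by $I$, where
$\psi=(\chi_i)_{i\in I}$ is a family of irreducible characters of $G$. For
$y\in G^J$, put $h_{\psi,i}(y)=\|f_\psi(\cdot,y)\|$ if $i$ is the least index in
$I$ with $X_J\not\le\ker\chi_i$, and $h_{\psi,i}(y)=0$ otherwise. Then
\[
\|f-P_If\|^2=\sum_{\psi,i}\|h_{\psi,i}\|^2 .
\]
Moves within $J$ preserve $X_J$ and commute with the decomposition, and a random
move has both its indices in $J$ with probability at least $1/6$. So the triangle
inequality gives $\sum_{\psi,i}\En(h_{\psi,i})\le6\,\En(f)$.

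Next, the map $t_{ij}^g:x_i\to x_ix_j^g$ is a product of three moves. If $i,j,g$
are uniformly random, the distribution of each of the three is bounded by a
constant times that of a random move. By (\ref{e:F}),
\[
\sum_{\psi,i}\sum_{j\in J}\sum_ya_{\chi_i}(y_j)h_{\psi,i}(y)^2
\le\frac14\sum_{i\ne j}\E_g\|f\circ t_{ij}^g-f\|^2\ll k^2\En(f).
\]
Apply Lemma~\ref{l:hardy} to each $h_{\psi,i}$ with the gauge $a_{\chi_i}$ and sum.
This gives (\ref{e:k}).

If $|J|<k/2$, split $I$ into non-empty sets $I_1,I_2$ of size at most $k/2$. Then
$P_I=P'_1P'_2$, where the projection $P'_\nu$ averages only the entries in $I_\nu$
over cosets of $X_J$. The range of $P'_\nu$ contains that of $P_{I_\nu}$, so
$\|f-P_If\|\le\|f-P_{I_1}f\|+\|f-P_{I_2}f\|$, and the first case applies. \eop

\paragraph{End of the proof of Theorem~\ref{t:main}.}
For $k\ge3$, take $N=G$ in Theorems~\ref{t:long} and~\ref{t:rel}, and use
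Lemma~\ref{l:easy}(a) for the upper bound. \eop

\subsection*{Final comments}

The classification of finite simple groups enters only through Lemma~\ref{l:qs};
Theorems~\ref{t:long} and~\ref{t:rel} do not depend on it. We have not tried to
compute the constants. We do not know whether the hypothesis on the Cayley graphs
can be dropped from the second statement of Corollary~\ref{c:S} when $|S_n|$ is
bounded, or whether $\gamma_\infty(N)$ can be replaced by $N'$ in
Theorem~\ref{t:pairs}(a).

\end{document}
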